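\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint,mathrsfs}
\usepackage[margin=3cm]{geometry}
\usepackage[citecolor=blue,colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\di}{\mathop{}\!\mathrm{d}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\meas}{\mathfrak{m}}
\newcommand{\haus}{\mathscr{H}}
\newcommand{\Hc}{\mathscr{H}^{h_c}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\Per}{Per}
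\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Minimal boundaries in collapsed $\RCD(K,N)$ spaces]{Partial regularity of minimal boundaries in collapsed $\RCD(K,N)$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a partial regularity theorem for perimeter minimizers and isoperimetric sets in $\RCD(K,N)$ spaces with arbitrary reference measure. Outside a set of codimension two, the blow-up is unique and is a half-space in $\R^n$, where $n$ is the essential dimension of the space. Outside a set of codimension three, every blow-up of a minimizer is a half-space in a product $\R\times Y$. Inside the regular set of the ambient space, singularities have codimension at least eight. The three exponents are sharp. Bounds of this kind were previously available for non collapsed spaces.
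\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

De Giorgi's structure theorem says that a set of finite perimeter in $\R^n$ blows up to a half-space at almost every point with respect to its perimeter measure. If the set minimizes the perimeter much more is true. By the work of De Giorgi, Federer and Simons, the blow-up is a half-space at all boundary points outside a set of dimension at most $n-8$, see \cite{Maggi,Simon}.

The first statement is known on every $\RCD(K,N)$ space $(X,\dist,\meas)$. Recall from \cite{BS} that such a space has an \emph{essential dimension} $n\le N$: the set $\cR_n$ of the points whose only tangent space is $\R^n$ has full measure. After \cite{ABS,BPS19}, Bru\`e, Pasqualetto and Semola proved the following.

\begin{theorem}[Corollary 3.2 in \cite{BPS21}]\label{thm:old}
Let $(X,\dist,\meas)$ be an $\RCD(K,N)$ space of essential dimension $n$ and let $E\subset X$ have finite perimeter. At $\Per_E$-a.e.\ point the only blow-up of $E$ is a half-space in $\R^n$.
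\end{theorem}

A main motivation for \cite{BPS21} was the second statement, the regularity of minimizers. This has been developed in the \emph{non collapsed} case $\meas=\haus^N$. Mondino and Semola \cite{MS} proved that the singular set of a minimizer has dimension at most $N-3$ when the space has no boundary, and Ding \cite{Ding} obtained the same bound for non collapsed limits of area-minimizing hypersurfaces. The singular set was then stratified in \cite{FMS}. These works use in an essential way that tangent spaces are cones of dimension $N$.

Both properties fail under collapse. Tangent spaces need not be cones, and their dimension can drop. Moreover, Pan and Wei \cite{PW} found Ricci limits $Y$ of essential dimension two whose singular set has arbitrarily large Hausdorff dimension. Since $(0,\infty)\times Y$ minimizes the perimeter in $\R\times Y$, the Hausdorff dimension of the singular set of a minimizer cannot be bounded in terms of $n$. To our knowledge, no bound on this set beyond Theorem \ref{thm:old} was available in collapsed spaces.

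In this paper we show that there is a sharp theory once size is measured with the reference measure. In particular:
\begin{itemize}
\item we extend the constancy of the dimension from codimension one to codimension two along minimal boundaries, and we bound their singular sets;
\item we prove an optimal estimate for the part of a minimal boundary that cannot be touched from both sides by balls of a given radius.
\end{itemize}

\subsection*{The size of the singular set}

We say that a set has \emph{codimension at least $c_0$} if, for every $0<c<c_0$, it is negligible for the Hausdorff-type measure with gauge $\meas(B_r(x))/r^c$. If $\meas=\haus^N$ this means that its Hausdorff dimension is at most $N-c_0$, and in general it implies that bound. The perimeter measure corresponds to $c=1$.

Our results hold for \emph{almost minimizing} sets, see Definition \ref{def:min}. This class contains local perimeter minimizers and isoperimetric sets. If $E$ is almost minimizing in an open set $\Omega$, we let $\Sing E$ be the set of those $x\in\partial E\cap\Omega$ at which some blow-up is not a half-space in $\R^n$. We call a blow-up \emph{split} if it has the form $(0,\infty)\times Y\subset\R\times Y$.

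\begin{theorem}\label{thm:main}
Let $(X,\dist,\meas)$ be an $\RCD(K,N)$ space of essential dimension $n$, with $N<\infty$, and let $E$ be almost minimizing in $\Omega\subset X$. Then:
\begin{itemize}
\item[i)] $\Sing E$ has codimension at least $2$;
\item[ii)] at every point of $\partial E\cap\Omega$ outside a set of codimension at least $3$ some blow-up is split, and every blow-up is split if $E$ is minimizing;
\item[iii)] $\Sing E\cap\cR_n$ has codimension at least $8$.
\end{itemize}
None of the three exponents can be increased.
\end{theorem}

\begin{corollary}\label{cor:iso}
At every boundary point outside a set of codimension at least two, the only blow-up of an isoperimetric set in an $\RCD(K,N)$ space is a half-space in $\R^n$.
\end{corollary}

The main point in i) is that $\partial E\setminus\cR_n$ has codimension at least two. The proof of Theorem \ref{thm:old} detects sets by means of test plans, and so it does not see sets of codimension larger than one. We use instead the \emph{rank} of a point, which counts the test functions whose gradients are independent there. A rank smaller than $n$ can occur for two reasons. The missing directions may be invisible in all tangent spaces: we exclude this, outside codimension two, by comparing the heat kernel at different scales. Otherwise they form an unbounded factor of every tangent space. In that case the rank of the tangent space is larger outside a set of codimension one, and the blow-up of a minimizer crosses this set orthogonally, which gains a second codimension. A stability property of the rank brings the information back to $X$. No monotonicity formula on $X$ is needed.

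\subsection*{Touching balls}

The orthogonality used above comes from the following estimate. We say that $x\in\partial E$ has \emph{touching balls of radius $r$} if there are $y^+\in E$ and $y^-\notin E$ with $\dist(x,y^\pm)=\dist(y^\pm,\partial E)=r$.

\begin{theorem}\label{thm:balls}
Let $(X,\dist,\meas)$ be an $\RCD(K,N)$ space and let $E$ be minimizing in $B_4(p)$. Then for every $0<r<1$
\[
\Per_E\big(\{x\in\partial E\cap B_1(p):\ x\text{ has no touching balls of radius }r\}\big)\le C(K,N)\,r^2\,\meas(B_1(p))\,.
\]
The exponent $2$ is sharp.
\end{theorem}

The use of equidistant sets and touching balls to study minimal boundaries goes back to Caffarelli and C\'ordoba \cite{CC}, and it was brought to non collapsed $\RCD$ spaces in \cite{MS}. Our proof combines the Laplacian comparison of Gigli, Mondino and Semola \cite{GMSe} with the Gauss-Green formula of \cite{BPS21}. The sharp constant in the trace bound of \cite{BPS21} is what makes the leading terms cancel.

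\medskip

Two limits of these results should be stated. First, regularity is meant in terms of blow-ups. One cannot expect $\partial E$ to be a manifold near a regular point, since there are collapsed Ricci limits with no manifold points \cite{HNW}. Second, the exponent $2$ in i) is attained where a minimizer meets the boundary of $X$. We do not prove that it improves to $3$ away from points with half-space tangents, as it does in the non collapsed case. Applied to $\R\times X$, that improvement would give a codimension two bound for the interior singular set of every collapsed space, which we do not know.

\section{Preliminaries}

Throughout, $(X,\dist,\meas)$ is an $\RCD(K,N)$ space with full support that is not a point. Without loss of generality $K\le0$ and $1<N<\infty$. We use freely that $X$ is proper and geodesic, that spheres are negligible, and that the Bishop-Gromov and Poincar\'e inequalities hold on balls. We write $f_{x,r}=\fint_{B_r(x)}f\di\meas$.

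\subsection{Heat flow and test functions}

For $0<t\le2$ the heat kernel satisfies
\begin{equation}\label{eq:gauss}
p_t(x,x)\ge\frac{C^{-1}}{\meas(B_{\sqrt t}(x))}\,,\qquad
\big(p_t+\sqrt t\,|\nabla_yp_t|+t|\partial_tp_t|\big)(x,y)\le\frac{C\,e^{-\dist^2(x,y)/5t}}{\meas(B_{\sqrt t}(x))}\,,
\end{equation}
with $C=C(K,N)$, see \cite{JLZ}, and \cite{Davies} for the time derivative. The heat flow satisfies the Bakry-\'Emery estimate \cite{AGS}
\begin{equation}\label{eq:BE}
|\nabla P_tf|^2\le e^{-2Kt}P_t|\nabla f|^2\quad\meas\text{-a.e.,}\qquad f\in H^{1,2}(X)\,.
\end{equation}

We let $\cT(X)$ be the linear span of the functions $P_t\varphi$ with $t>0$ and $\varphi\in C_c(X)$. This class does not change when $\dist$ and $\meas$ are rescaled. By \eqref{eq:gauss}, $\Lip(P_t\varphi)\le Ct^{-1/2}\|\varphi\|_\infty$ for $t\le1$, and for $u\in\cT(X)$ both $u$ and $\Delta u$ are bounded, Lipschitz and in $H^{1,2}(X)$. In particular
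\begin{equation}\label{eq:liptime}
\Lip(P_tu-u)\le Ct\Lip(\Delta u)\,,\qquad 0<t\le1\,.
\end{equation}
It follows that $\cT(X)$ is separable for the seminorm $\Lip$. We fix a countable dense subset $\cT_0(X)$.

For $u=(u_1,\dots,u_k)\in\cT(X)^k$ we denote by $G_u=(\nabla u_a\cdot\nabla u_b)_{a,b}$ the Gram matrix and by $G_u(x,r)$ its average on $B_r(x)$. By the second order calculus of \cite{Gigli18}, the entries of $G_u$ belong to $H^{1,2}(X)$ and
\begin{equation}\label{eq:bochner}
\int|\nabla G_u|^2\di\meas\le C(k)\Lip(u)^2\int\big(|\Delta u|^2+|K||\nabla u|^2\big)\di\meas\,.
\end{equation}

\subsection{Convergence and splitting}

Let $(X_i,\dist_i,\meas_i,x_i)$ be $\RCD(K,N)$ spaces converging to $Z$ in the pointed measured Gromov-Hausdorff (pmGH) sense. We realize the convergence in a common proper metric space. We need the following facts.
\begin{itemize}
\item[(F1)] For $u\in\cT(Z)^k$ there are $u^i\in\cT(X_i)^k$ such that $\sup_i\int|\nabla G_{u^i}|^2\di\meas_i<\infty$ and $G_{u^i}(z_i,r)\to G_u(z,r)$ whenever $z_i\to z$ and $r>0$.

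Indeed, if $\varphi$ is continuous with compact support in the common space, then $P^i_t\varphi\to P_t\varphi$ strongly in $H^{1,2}$, see \cite{GMSa,AH17}. The Lipschitz constants and the $L^2$ norms of the Laplacians are uniformly bounded, so \eqref{eq:bochner} applies.
\item[(F2)] Equi-Lipschitz functions that vanish at $x_i$ and have uniformly bounded Laplacians subconverge locally uniformly and strongly in $H^{1,2}_{\rm loc}$, and their Laplacians converge weakly \cite{AH18}.
\item[(F3)] The essential dimension is lower semicontinuous \cite{Kitabeppu}.
\item[(F4)] An $\RCD(0,N)$ space splits off a factor $\R$ along any line \cite{Gigli13}. If it carries $k$ harmonic functions with orthonormal gradients, then it is isomorphic to $\R^k\times Y$ and these functions are the Euclidean coordinates, see \cite[Lemma 1.21]{AnBS}. Here $Y$ is a point or an $\RCD(0,N)$ space. Gradients and the heat flow tensorize on such products \cite{AGS}.
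\end{itemize}

\subsection{Codimension}

For $c>0$ set $h_c(B_r(x))=\meas(B_r(x))/r^c$ and
\[
\Hc_\delta(A)=\inf\Big\{\sum_jh_c(B_{r_j}(x_j)):\ A\subset\bigcup_jB_{r_j}(x_j),\ r_j\le\delta\Big\}\,.
\]
We call $A$ \emph{$c$-negligible} if $\Hc_\delta(A)=0$ for every $\delta>0$. Thus $A$ has codimension at least $c_0$ if it is $c$-negligible for all $0<c<c_0$. Both notions are stable under countable unions. The next two lemmas are standard, and we prove them in the form that we need.

\begin{lemma}\label{lem:weak}
Let $f\in H^{1,2}(X)$, $0<c<2$, $0<\rho\le1$ and $\eta>0$. Then
\[
\Hc_{5\rho}\Big(\Big\{x:\ \sup_{r\le\rho}|f_{x,r}-f_{x,\rho}|>\eta\Big\}\Big)\le C(K,N,c)\,\frac{\rho^{2-c}}{\eta^2}\int|\nabla f|^2\di\meas\,.
\]
Moreover $\sup_{r\le1}r^c\fint_{B_r(x)}|\nabla f|^2\di\meas<\infty$ outside a $c$-negligible set.
\end{lemma}

\begin{proof}
Let $O_M$ be the set of those $x$ such that $r^c\fint_{B_r(x)}|\nabla f|^2\di\meas>M$ for some $r\le\rho$. The $5r$-covering lemma gives $\Hc_{5\rho}(O_M)\le CM^{-1}\int|\nabla f|^2\di\meas$. As $M$ and $\rho$ are arbitrary, the second claim follows. If $x\notin O_M$, the Poincar\'e inequality on the balls $B_{2^{-j}\rho}(x)$ yields $|f_{x,r}-f_{x,\rho}|^2\le C_1M\rho^{2-c}$ for all $r\le\rho$. The first claim follows by choosing $M=\eta^2\rho^{c-2}/C_1$.
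\end{proof}

\begin{lemma}\label{lem:density}
A set $S\subset X$ is $c$-negligible provided that, for every $x\in S$,
\begin{equation}\label{eq:density}
\lim_{r\to0}\frac{\Hc_{r/2}(S\cap B_r(x))}{h_c(B_r(x))}=0\,.
\end{equation}
\end{lemma}

\begin{proof}
We can assume that $S$ is bounded. Fix $\eps>0$ and let $S_j$ be the set of those $x\in S$ where the ratio is less than $\eps$ for all $r\le2/j$. Let $\delta\le1/j$. If a ball $B$ of radius $r\le\delta$ contains a point $x\in S_j$, then
\[
\Hc_\delta(S_j\cap B)\le\eps\,h_c(B_{2r}(x))\le C\eps\,h_c(B)\,.
\]
Hence $\Hc_\delta(S_j)\le C\eps\,\Hc_\delta(S_j)<\infty$. If $C\eps<1$ each $S_j$ is $c$-negligible, and $S=\bigcup_jS_j$.
\end{proof}

Given $X_i\to Z$ and sets $A_i\subset B_1(x_i)$, the \emph{limit set} $A\subset Z$ is the compact set of all subsequential limits of points $z_i\in A_i$.

\begin{remark}\label{rem:federer}
If $A$ is $c$-negligible, then $\Hc_\delta(A_i)\to0$ for every $\delta>0$. Indeed, a finite cover of $A$ by open balls gives a cover of $A_i$ for large $i$ after moving the centres to $X_i$, and the measures of the balls converge. By Lemma \ref{lem:density}, a set $S$ is therefore $c$-negligible if, for every $x\in S$ and every converging sequence of rescalings at $x$ with radii $r_i\to0$, some subsequence of the sets $S\cap B_{r_i}(x)$ has a $c$-negligible limit set. This is Federer's reduction argument.
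\end{remark}

\subsection{Minimizing sets}

We refer to \cite[Section 2]{BPS21} for sets of locally finite perimeter and their blow-ups.

\begin{definition}\label{def:min}
Let $E\subset X$ have locally finite perimeter and let $\Omega\subset X$ be open. We say that $E$ is \emph{minimizing} in $\Omega$ if $\Per_E(\Omega')\le\Per_F(\Omega')$ whenever $\Omega'$ is open and $E\triangle F\Subset\Omega'\Subset\Omega$. We say that $E$ is \emph{almost minimizing} in $\Omega$ if
\[
\Per_E(B_r(x))\le(1+\omega(r))\Per_F(B_r(x))\qquad\text{whenever }E\triangle F\Subset B_r(x)\,,
\]
for $x$ in any given compact subset of $\Omega$ and $r$ small. Here $\omega$ may depend on the compact set, and $\omega(r)\to0$ as $r\to0$.
\end{definition}

By \cite[Theorem 4.2 and Lemma 5.1]{KKLS}, an almost minimizing set has a representative which is open in $\Omega$ and satisfies, for $x\in\partial E\cap\Omega$ and $r$ small (locally uniformly in $x$),
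\begin{equation}\label{eq:dens}
\frac1C\le\frac{\meas(E\cap B_r(x))}{\meas(B_r(x))}\le1-\frac1C\,,\qquad \frac1C\le\frac{r\Per_E(B_r(x))}{\meas(B_r(x))}\le C\,,
\end{equation}
with $C=C(K,N)$. We always use this representative. In particular $\meas(\partial E\cap\Omega)=0$. If $E$ is minimizing, \eqref{eq:dens} holds whenever $r\le1$ and $B_{2r}(x)\subset\Omega$.

\begin{itemize}
\item[(F5)] Let $E$ be almost minimizing, $x\in\partial E\cap\Omega$ and $r_i\to0$. Along a subsequence the rescaled spaces converge to an $\RCD(0,N)$ space $Z$, and $E$ converges in $L^1_{\rm loc}$ to a set $F$ that is minimizing in $Z$. The perimeter measures converge weakly. See \cite[Corollary 3.4 and Proposition 3.9]{ABS}. By \eqref{eq:dens}, limits of points of $\partial E$ belong to $\partial F$.
\end{itemize}

\begin{remark}\label{rem:iso}
Isoperimetric sets are almost minimizing in $X$. We recall the argument, which is that of \cite{APP}. By \cite[Corollary 1.3]{APPV}, a nontrivial isoperimetric set $E$ and its complement have open representatives. Fix a ball in each of them, at positive distance from $\partial E$. By \cite[Theorem 1.1]{APP}, adding or removing a ball of radius $\rho\le R$ increases the perimeter of any set by at most $C(K,N,R)/\rho$ times the change of volume. If $E\triangle F\Subset B_r(x)$ with $r$ small and $B_r(x)\cap\partial E\ne\emptyset$, we can restore the volume of $F$ by enlarging one of the two fixed balls. This gives
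\[
\Per_E(B_r(x))\le\Per_F(B_r(x))+\Lambda\,\meas(E\triangle F)\,,
\]
with $\Lambda$ independent of $F$. Finally $\meas(E\triangle F)\le Cr(\Per_E+\Per_F)(B_r(x))$ by the Poincar\'e inequality. Thus Corollary \ref{cor:iso} follows from Theorem \ref{thm:main}.
\end{remark}

We also need the following two results.

\begin{theorem}[Section 5 in \cite{GMSe}]\label{thm:lap}
Let $E$ be minimizing in $\Omega$ and let $d=\dist(\cdot,\overline E)$. Then $\Delta d\le|K|\,d$ in the sense of distributions on any open subset of $X\setminus\overline E$ all of whose points have a nearest point to $\overline E$ in $\Omega$.
\end{theorem}

\begin{theorem}[Proposition 4.2, Theorem 5.2 and Lemma 5.3 in \cite{BPS21}]\label{thm:GG}
Let $E$ have finite perimeter and measure, and let $V$ be a vector field with $|V|\le1$ whose divergence is a finite measure. Then $\Div V$ does not charge the part of the essential boundary of $E$ outside the reduced boundary $\mathcal FE$, and
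\[
\Big|\int_{E^{(1)}\cup\mathcal FE}\psi\di\Div V+\int_E\nabla\psi\cdot V\di\meas\Big|\le\int|\psi|\di\Per_E\qquad\text{for every }\psi\in\Lip_c(X)\,.
\]
Here $E^{(1)}$ is the set of points where $E$ has density one.
\end{theorem}

\section{Touching balls}\label{sec:balls}

We prove Theorem \ref{thm:balls} by estimating the defect in the Laplacian comparison in two ways. Minimality shows that its mass within distance $r$ from $E$ is of order $r^2$. On the other hand, this mass controls the perimeter of the set of points whose normal geodesics stop before distance $r$.

\begin{proof}[Proof of Theorem \ref{thm:balls}]
The sharpness is shown in Section \ref{sec:example}. Normalize $\meas(B_1(p))=1$. By \eqref{eq:dens} we can assume $r\le1/100$. Passing to the complement exchanges $y^+$ and $y^-$, so it is enough to bound the perimeter of the set where $y^-$ does not exist.

Set $d=\dist(\cdot,\overline E)$, $W=B_3(p)\cap\{d<1/2\}$ and $U=W\setminus\overline E$. We have $|\nabla d|=1$ a.e.\ on $U$ and $\nabla d=0$ a.e.\ on $\overline E$. By Theorem \ref{thm:lap},
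\[
\mu:=|K|\,d\,\meas-\Delta d
\]
is a nonnegative Radon measure on $U$. Covering $\partial E$ with balls of radius $s$ and using \eqref{eq:dens} we get
\begin{equation}\label{eq:tube}
\meas\big(B_3(p)\cap\{0<d<s\}\big)\le Cs\,,\qquad 0<s\le1/10\,.
\end{equation}

\smallskip\noindent\textbf{Step 1.} We claim that
\begin{equation}\label{eq:flux}
\int_U\psi\di\mu=\int\psi\di\Per_E+\int_U\big(\nabla\psi\cdot\nabla d+|K|\,d\,\psi\big)\di\meas\qquad\text{for every }\psi\in\Lip_c(W)\,.
\end{equation}
Let $\eta_\eps=\min\{1,(d/\eps-1)^+\}$ and $\sigma_\eps=|\nabla\eta_\eps|\meas$. Testing the definition of $\mu$ with $\psi\eta_\eps$ gives
\[
\int_U\psi\eta_\eps\di\mu=\int\psi\di\sigma_\eps+\int_U\eta_\eps\big(\nabla\psi\cdot\nabla d+|K|\,d\,\psi\big)\di\meas\,.
\]
The masses $\sigma_\eps(W)$ are bounded, by \eqref{eq:tube}. Hence $\mu$, extended by zero, is locally finite on $W$. Moreover $\sigma_\eps$ converges weakly in $W$ to a measure $\sigma$ concentrated on $\partial E$, and \eqref{eq:flux} holds with $\sigma$ in place of $\Per_E$. In other words, $\Div\nabla d=\sigma-\mu+|K|\,d\,\meas$ on $W$.

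Since $1-\eta_\eps\to\chi_E$ in $L^1(W)$, lower semicontinuity gives $\sigma\ge\Per_E$. Conversely, let $\psi\ge0$. We apply Theorem \ref{thm:GG} to the intersection of $E$ with a large ball and to $V=\chi\nabla d$, where $\chi\in\Lip_c(W)$ is a cut-off function equal to $1$ near the support of $\psi$. By \eqref{eq:dens}, $\partial E\cap W$ lies in the essential boundary of $E$, so $\sigma$ is concentrated on $\mathcal FE$. As $V=0$ a.e.\ on $E$, we obtain $\int\psi\di\sigma\le\int\psi\di\Per_E$. This proves \eqref{eq:flux}.

\smallskip\noindent\textbf{Step 2.} We claim that
\begin{equation}\label{eq:mass}
\mu\big(B_2(p)\cap\{0<d\le r\}\big)\le Cr^2\,.
\end{equation}
Let $\varphi=\min\{1,(5-2\dist(p,\cdot))^+\}$, $s=2r$ and $\zeta=(\varphi-d/s)^+\in\Lip_c(W)$. Set $w=1-(1-\zeta)(1-\chi_E)$. The sets $\{w>t\}$ with $0<t<1$ are competitors for $E$ in $B_3(p)$. By the coarea formula and the Leibniz rule,
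\[
\Per_E(B_3(p))\le|Dw|(B_3(p))\le\int_{B_3(p)}(1-\zeta)\di\Per_E+\int_U|\nabla\zeta|\di\meas\,.
\]
Hence $\int\zeta\di\Per_E\le\int_U|\nabla\zeta|\di\meas$, and \eqref{eq:flux} yields
\[
\int_U\zeta\di\mu\le\int_U\big(|\nabla\zeta|+\nabla\zeta\cdot\nabla d+|K|\,d\,\zeta\big)\di\meas\,.
\]
On $U\cap\{\zeta>0\}$ we have $d<s$ and, since $\sqrt{1+a}\le1+a/2$,
\[
|\nabla\zeta|=\frac1s\sqrt{1-2s\nabla\varphi\cdot\nabla d+s^2|\nabla\varphi|^2}\le\frac1s-\nabla\varphi\cdot\nabla d+2s=-\nabla\zeta\cdot\nabla d+2s\,.
\]
So $\int_U\zeta\di\mu\le Cs^2$ by \eqref{eq:tube}. As $\zeta\ge1/2$ on $B_2(p)\cap\{d\le r\}$, \eqref{eq:mass} follows.

\smallskip\noindent\textbf{Step 3.} The points of $\partial E\cap B_1(p)$ for which $y^-$ does not exist form a relatively open set. Let $A$ be a nonempty compact subset of it. The function $e=\dist(\cdot,A)-d$ is nonnegative, and it does not vanish on $\{d=r\}$. As $X$ is proper, there is $0<\delta\le r$ such that $e\ge\delta$ on $\{d=r\}$. Therefore
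\[
\psi=(1-e/\delta)^+\chi_{\{d\le r\}}
\]
is Lipschitz. It equals $1$ on $A$ and is supported in $B_2(p)\cap\{d\le r\}$. Almost everywhere on $U\cap\{\psi>0\}$,
\[
\nabla\psi\cdot\nabla d=\delta^{-1}\big(1-\nabla\dist(\cdot,A)\cdot\nabla d\big)\ge0\,.
\]
By \eqref{eq:flux} and \eqref{eq:mass} we get $\Per_E(A)\le\int_U\psi\di\mu\le Cr^2$. We conclude by inner regularity.
\end{proof}

To pass from perimeter to codimension we relax the touching condition.

\begin{definition}
Let $0<\delta\le1$. A point $x\in\partial E$ is \emph{$(\delta,r)$-flat} if there are $y^+\in E$ and $y^-\notin E$ with $\dist(y^\pm,\partial E)>r$ and $\dist(x,y^\pm)<(1+\delta)r$.
\end{definition}

\begin{lemma}\label{lem:flat}
Let $x\in\partial E$ be $(\delta_i,s_i)$-flat, and let $r_i\to0$ satisfy $s_i/r_i\to\infty$ and $\delta_is_i/r_i\to0$. Then every blow-up $F\subset Z$ of $E$ at $x$ along $r_i$ is split.
\end{lemma}

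\begin{proof}
Let $\gamma_i^\pm$ be unit speed geodesics from $x$ to $y_i^\pm$. For $\delta_is_i<s<s_i$, the ball of radius $s-\delta_is_i$ centred at $\gamma^\pm_i(s)$ lies in $B_{s_i}(y_i^\pm)$. Hence it lies in $E$ or in $X\setminus E$, according to the sign. In the limit we find two rays $\gamma^\pm$ from the base point such that, up to negligible sets, $B_s(\gamma^+(s))\subset F$ and $B_s(\gamma^-(s))\subset Z\setminus F$ for every $s>0$. These balls are disjoint, so the two rays form a line. By (F4), $Z=\R\times Y$ along this line. The two families of balls exhaust the two half-spaces, so $F=(0,\infty)\times Y$.
\end{proof}

\begin{corollary}\label{cor:three}
Let $E$ be minimizing in $B_4(p)$ and let $\Sigma_{\delta,r}$ be the set of points of $\partial E\cap B_{1/2}(p)$ that are not $(\delta,r)$-flat. Then its $r$-neighbourhood satisfies
\begin{equation}\label{eq:mink}
\meas\big(B_r(\Sigma_{\delta,r})\big)\le C(K,N,\delta)\,r^3\,\meas(B_1(p))\,,\qquad0<r<1/2\,.
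\end{equation}
If $E$ is minimizing in $\Omega$, every point of $\partial E\cap\Omega$ outside a set of codimension at least $3$ is $(\delta,2^{-j})$-flat for every $\delta$ and all large $j$. At such points every blow-up is split.
\end{corollary}

\begin{proof}
Let $\{x_l\}$ be a maximal $r$-separated subset of $\Sigma_{\delta,r}$. The balls $B_{\delta r/2}(x_l)$ are disjoint, and none of them contains a point with touching balls of radius $(1+\delta/2)r$. By \eqref{eq:dens} and Theorem \ref{thm:balls},
\[
\sum_l\meas(B_{2r}(x_l))\le Cr\sum_l\Per_E(B_{\delta r/2}(x_l))\le Cr^3\,\meas(B_1(p))\,.
\]
This proves \eqref{eq:mink} and shows that $\Hc_{2r}(\Sigma_{\delta,r})\le Cr^{3-c}\meas(B_1(p))$. For $c<3$ the latter bound is summable over $r=2^{-j}$, so $\limsup_j\Sigma_{\delta,2^{-j}}$ is $c$-negligible. The second statement follows by scaling and taking countable unions. At a point as in that statement, given any $r_i\to0$, a diagonal argument provides $\delta_i$ and dyadic radii $s_i$ as in Lemma \ref{lem:flat}.
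\end{proof}

\section{The rank of a point}\label{sec:rank}

This section concerns the ambient space only. The following notion is a pointwise version of the local dimension of the capacitary tangent module of \cite{DGP}, which was considered in \cite{BPS21}. We write $\lambda_{\min}$ for the least eigenvalue.

\begin{definition}
The \emph{rank} $\rk(x)$ of $x\in X$ is the supremum of the integers $k\ge1$ for which there is $u\in\cT(X)^k$ with
\[
\liminf_{r\to0}\lambda_{\min}\big(G_u(x,r)\big)>0\,.
\]
If there is no such $k$ we set $\rk(x)=0$.
\end{definition}

The rank is invariant under rescaling. The condition on $u$ is preserved by perturbations whose gradients are uniformly small near $x$. Hence we may require $u\in\cT_0(X)^k$. We may also allow functions $P_t\varphi$ with $\varphi$ merely bounded and continuous: by \eqref{eq:gauss}, cutting $\varphi$ off outside a large ball is such a perturbation.

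Let $\cG$ be the set of those $x$ such that for all $u,v\in\cT_0(X)$ there is $c<2$ with
\[
\sup_{r\le1}r^c\fint_{B_r(x)}|\nabla(\nabla u\cdot\nabla v)|^2\di\meas<\infty\,.
\]
By Lemma \ref{lem:weak}, $X\setminus\cG$ has codimension at least $2$.

\subsection{Stability}

A limit of points of low rank may have high rank. The next result says that such points can be ignored in any codimension less than two.

\begin{proposition}\label{prop:stab}
Let $(X_i,\dist_i,\meas_i,x_i)\to Z$ be a pmGH converging sequence of $\RCD(K,N)$ spaces, $k\ge0$ and $0<c<2$. Let $A_i\subset B_1(x_i)$ consist of points of rank at most $k$, and let $A$ be the limit set. If $A\cap\{\rk\le k\}$ is $c$-negligible in $Z$, then $\Hc_\delta(A_i)\to0$ for every $\delta>0$.
\end{proposition}

\begin{proof}
Fix $\eps>0$. Cover $A\cap\{\rk\le k\}$ by open balls $B_l$ of radius at most $\delta$ with $\sum_lh_c(B_l)<\eps$.

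Let $(u^j,\eta_j)_{j\ge1}$ enumerate the pairs formed by an element of $\cT_0(Z)^{k+1}$ and a positive rational number. Let $u^{j,i}\in\cT(X_i)^{k+1}$ approximate $u^j$ as in (F1). By Lemma \ref{lem:weak} we can choose $0<\rho_j\le\min\{1,\eta_j,\delta/5\}$, independent of $i$, so that
\[
O_{j,i}=\Big\{z\in X_i:\ \sup_{r\le\rho_j}|G_{u^{j,i}}(z,r)-G_{u^{j,i}}(z,\rho_j)|>\eta_j\Big\}\quad\text{satisfies}\quad\Hc_\delta(O_{j,i})\le2^{-j}\eps\,.
\]
The sets $U_j=\{z\in Z:\lambda_{\min}(G_{u^j}(z,\rho_j))>2\eta_j\}$ are open. They cover $\{\rk>k\}$, because for each such point $z$ there is $j$ with $\lambda_{\min}(G_{u^j}(z,r))>2\eta_j$ for all $r\le\eta_j$. So finitely many of the sets $B_l$ and $U_j$ cover $A$.

Move the centres of these finitely many balls to converging points of $X_i$. By (F1), for large $i$ every $z\in A_i$ either lies in one of the resulting balls or satisfies $\lambda_{\min}(G_{u^{j,i}}(z,\rho_j))>2\eta_j$ for some $j$. In the second case $z\in O_{j,i}$, since otherwise $\rk(z)\ge k+1$. Therefore $\limsup_i\Hc_\delta(A_i)\le2\eps$.
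\end{proof}

\subsection{Tangent spaces at points of low rank}

Let $x\in\cG$ and let $k$ be an integer with $1\le k\le\rk(x)$. Choose $u\in\cT_0(X)^k$ as in the definition of the rank. By the Poincar\'e inequality, $G_u(x,r)$ converges at a polynomial rate to a positive definite matrix. After a linear change of $u$ we therefore have, for some $0<\eps<1$,
\begin{equation}\label{eq:morrey}
\fint_{B_r(x)}\big(|G_u-\mathrm{Id}|+r|\nabla G_u|\big)\di\meas\le Cr^\eps\,,\qquad0<r\le1\,.
\end{equation}
Set $\bar u=u-u(x)$. By (F2) and (F4), every sequence $r_i\to0$ has a subsequence along which
\begin{equation}\label{eq:split}
\text{the tangent space is $\R^k\times Y$ and $\bar u/r_i$ converges to the projection onto $\R^k$.}
\end{equation}
By (F3), $k\le n$, and $Y$ is a point if $k=n$.

We first show that, if $k<n$, the factors $Y$ cannot all be points. For Ricci limit spaces, Ren \cite{Ren} has recently proved by an entropy method that $\cR_k$ is empty for $k<n$. The rate in \eqref{eq:morrey} allows a short direct argument on $\RCD$ spaces. The idea that the heat kernel is almost invariant along a vector field with small derivative comes from \cite{BS}.

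\begin{proposition}\label{prop:nocollapse}
Suppose that $u\in\cT(X)^k$ satisfies \eqref{eq:morrey} at $x$ and that $Y$ is a point whenever \eqref{eq:split} holds. Then $k=n$.
\end{proposition}

\begin{proof}
Assume $k<n$. Constants may depend on $x$ and $u$, but not on the scales $r$ and $t$. All blow-ups of $\bar u$ are isometries, so there is $r_0\le1/4$ such that
\[
\tfrac12\dist(x,\cdot)\le|\bar u|\le2\dist(x,\cdot)\qquad\text{on }B_{4r_0}(x)\,.
\]

\smallskip\noindent\textbf{Step 1.} We compare averages at different scales using only derivatives along the fields $\nabla u_a$. Fix a smooth $\chi\colon\R\to[0,1]$ with $\chi=1$ on $(-\infty,1/4]$ and $\chi=0$ on $[1,\infty)$. For $r\le r_0$ let $w_r=r^{-k}\chi(|\bar u|^2/r^2)$ on $B_{4r_0}(x)$, extended by zero. It vanishes outside $B_{2r}(x)$ and equals $r^{-k}$ on $B_{r/4}(x)$. So $M(r)=\int w_r\di\meas$ is comparable to $\meas(B_r(x))/r^k$. With $V=\sum_a\bar u_a\nabla u_a$ we compute
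\[
r\partial_rw_r+\Div(w_rV)=w_r\big(\operatorname{tr}G_u-k+\bar u\cdot\Delta u\big)+2r^{-k-2}\chi'\big(|\bar u|^2/r^2\big)\big\langle(G_u-\mathrm{Id})\bar u,\bar u\big\rangle\,.
\]
By \eqref{eq:morrey}, for any locally Lipschitz $h\colon X\to[0,1]$,
\begin{equation}\label{eq:average}
\Big|r\frac{\di}{\di r}\int hw_r\di\meas\Big|\le CM(r)\Big(r^\eps+r\sum_a\fint_{B_{2r}(x)}|\nabla u_a\cdot\nabla h|\di\meas\Big)\,.
\end{equation}
Taking $h=1$ and integrating, we get
\begin{equation}\label{eq:M}
C^{-1}\le M(r)\le C\,,\qquad0<r\le r_0\,.
\end{equation}

\smallskip\noindent\textbf{Step 2.} For $t\le r_0^2$ let $q_t(y)=p_{2t}(y,y)=\|p_t(y,\cdot)\|_{L^2}^2$, which is comparable to $1/\meas(B_{\sqrt t}(y))$. Consider the bilinear form
\[
Q_t(f,g)=e^{-2Kt}P_t(\nabla f\cdot\nabla g)-\nabla P_tf\cdot\nabla P_tg\,.
\]
It is nonnegative a.e.\ by \eqref{eq:BE}. We claim that every component $v$ of $u$ satisfies
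\begin{equation}\label{eq:invariance}
|\nabla v\cdot\nabla\log q_t|\le C\big(1+\sqrt{Q_t(v,v)/t}\,\big)\qquad\meas\text{-a.e.}
\end{equation}
Fix $y_0$ and set $\varphi=p_t(y_0,\cdot)$. By \eqref{eq:gauss}, $Q_t(\varphi,\varphi)\le C\Lip(\varphi)^2\le Cq_t(y_0)^2/t$. The Cauchy-Schwarz inequality for $Q_t$ gives
\[
|\nabla P_tv\cdot\nabla P_t\varphi|\le C|P_t(\nabla v\cdot\nabla\varphi)|+Cq_t(y_0)\sqrt{Q_t(v,v)/t}\qquad\meas\text{-a.e.}
\]
The function $P_t(\nabla v\cdot\nabla\varphi)$ is continuous. Its value at $y_0$ is
\[
\int\varphi\,\nabla v\cdot\nabla\varphi\di\meas=-\frac12\int\varphi^2\Delta v\di\meas\,,
\]
which is at most $Cq_t(y_0)$ in absolute value.

By \eqref{eq:gauss} and the symmetry of the kernel, the map $y\mapsto p_t(y,\cdot)\in L^2(\meas)$ is locally Lipschitz, with constant at most $C\sqrt{q_t(y_0)/t}$ near $y_0$. Hence $|\nabla q_t|\le Cq_t/\sqrt t$. Moreover the function
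\[
q_t(y)-2P_t\varphi(y)+q_t(y_0)=\|p_t(y,\cdot)-\varphi\|^2_{L^2}
\]
has Lipschitz constant $O(\rho)$ on $B_\rho(y_0)$ as $\rho\to0$, for fixed $t$. It follows that
\[
|\nabla P_tv\cdot\nabla q_t|\le Cq_t\big(1+\sqrt{Q_t(v,v)/t}\,\big)
\]
a.e.\ in a neighbourhood of $y_0$, with $C$ independent of $y_0$, and so a.e.\ on $X$. By \eqref{eq:liptime} we can replace $P_tv$ with $v$. This proves \eqref{eq:invariance}.

\smallskip\noindent\textbf{Step 3.} We claim that
\begin{equation}\label{eq:Q}
\fint_{B_{2r}(x)}Q_t(v,v)\di\meas\le Ctr^{\eps-2}\,,\qquad\sqrt t\le r\le r_0\,.
\end{equation}
Let $g=|\nabla v|^2$. By \eqref{eq:liptime}, $Q_t(v,v)\le P_tg-g+Ct$. Let $\eta=\min\{1,(3-\dist(x,\cdot)/r)^+\}$. Then
\[
\int\eta\,Q_t(v,v)\di\meas\le Ct\,\meas(B_r(x))+\int_0^t\!\!\int|\nabla P_s\eta||\nabla g|\di\meas\di s\,.
\]
For $s\le r^2$, \eqref{eq:BE} and \eqref{eq:gauss} give $|\nabla P_s\eta|\le Cr^{-1}\exp(-\dist^2(x,\cdot)/Cr^2)$. For every $R\ge r$ we have $\fint_{B_R(x)}|\nabla g|\di\meas\le Cr^{\eps-1}$: this follows from \eqref{eq:morrey} if $R\le1$, and from $|\nabla g|\in L^2(\meas)$ otherwise. Since $\meas(B_{jr}(x))\le Ce^{Cj}\meas(B_r(x))$, summing over annuli of width $r$ yields \eqref{eq:Q}.

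\smallskip\noindent\textbf{Step 4.} By \eqref{eq:M} there is $L$, independent of $t$, such that $t^{k/2}q_t\le L$ on $B_{2\sqrt t}(x)$. Define
\[
h_t=\min\big\{1,\big(\log(t^{k/2}q_t/L)\big)^+\big\}\,.
\]
Then $\int h_tw_{\sqrt t}\di\meas=0$. By \eqref{eq:M}, \eqref{eq:invariance} and \eqref{eq:Q}, the right-hand side of \eqref{eq:average} with $h=h_t$ is at most $Cr^{\eps/2}$ for $r\ge\sqrt t$. Integrating in $r$ we obtain
\[
\int h_tw_r\di\meas\le Cr^{\eps/2}\,,\qquad\sqrt t\le r\le r_0\,.
\]
If $y\in\cR_n$, then $\meas(B_{2\rho}(y))/\meas(B_\rho(y))\to2^n$ as $\rho\to0$. Since $k<n$, this gives $\meas(B_\rho(y))=o(\rho^k)$, and so $h_t(y)\to1$ as $t\to0$. As $\cR_n$ has full measure, we conclude that $M(r)\le Cr^{\eps/2}$. This contradicts \eqref{eq:M}.
\end{proof}

The next observation is that a factor $Y$, once it is visible at a small scale, stays visible at all smaller scales.

\begin{corollary}\label{cor:dichotomy}
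Let $x\in\cG$ and $k=\rk(x)$. Then $k\le n$. If $k=n$, then $x\in\cR_n$. If $k<n$, every tangent space at $x$ has the form $\R^k\times Y$ with $Y$ unbounded.
\end{corollary}

\begin{proof}
The first two claims were observed after \eqref{eq:split}. The last one is clear if $k=0$, since $X$ is geodesic and not a point. Let $1\le k<n$ and set
\[
a(r)=r^{-2}\max\big\{\dist^2(x,z)-|\bar u(z)|^2:\ \dist(x,z)\le r\big\}\,.
\]
Suppose that \eqref{eq:split} holds along $r_i$, and let $R\in[0,\infty]$ be the supremum of the distance from the base point in $Y$. Then
\begin{equation}\label{eq:a}
a(\lambda_ir_i)\to\min\{1,R/\lambda\}^2\qquad\text{whenever }\lambda_i\to\lambda\in(0,\infty)\,.
\end{equation}
By Proposition \ref{prop:nocollapse}, $R>0$ for some sequence, so $\limsup_{r\to0}a(r)=1$. By \eqref{eq:a} and compactness, $a(r)\ge1/2$ implies $a(r/2)\ge1/2$ when $r$ is small enough. Hence there is $\bar r>0$ such that $a(2^{-j}\bar r)\ge1/2$ for all $j\ge0$.

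Now let $r_i$ be any sequence as in \eqref{eq:split} and let $L>0$. For large $i$ there is $\lambda_i\in[L,2L]$ such that $\lambda_ir_i$ has the form $2^{-j}\bar r$. Then \eqref{eq:a} gives $R\ge L/\sqrt2$. So $R=\infty$.
\end{proof}

\subsection{The rank along a hyperplane}

\begin{lemma}\label{lem:zero}
In an unbounded $\RCD(0,N)$ space $Y$, the set $D=\{\rk=0\}$ has codimension at least $1$.
\end{lemma}

\begin{proof}
Fix $y_0\in Y$ and $0<c<1$. Choose $p$ with $\dist(p,y_0)=10$ and $\psi\in C^\infty_c((0,\infty))$ with $\psi'=1$ on $[5,15]$. The function $\varphi=\psi(\dist(p,\cdot))$ satisfies $|\nabla\varphi|=1$ a.e.\ on $B_5(y_0)$. Its Laplacian is a finite measure, by the Laplacian comparison \cite{Gigli15}.

For small $s>0$ let $t=s^2$ and $g=|\nabla P_t\varphi|^2$. The function $b=P_t|\nabla\varphi|^2-g$ is nonnegative by \eqref{eq:BE}, and
\[
\int b\di\meas=\int\nabla\varphi\cdot\nabla(\varphi-P_{2t}\varphi)\di\meas\le C\|\varphi-P_{2t}\varphi\|_\infty\le Cs\,.
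\]
The same integral equals $2\int_0^t\|\Delta P_\tau\varphi\|^2_{L^2}\di\tau\ge2t\|\Delta P_t\varphi\|^2_{L^2}$. So $\int|\nabla g|^2\di\meas\le C/s$ by \eqref{eq:bochner}. Also, $P_t|\nabla\varphi|^2\ge3/4$ on $B_2(y_0)$ for small $s$.

Let $y\in D\cap B_1(y_0)$. If $g_{y,s}\le1/2$, then $b_{y,s}\ge1/4$. By the $5r$-covering lemma, the set of such points has $\Hc_{5s}$-content at most $Cs^{-c}\int b\di\meas\le Cs^{1-c}$. If instead $g_{y,s}>1/2$, then $|g_{y,r}-g_{y,s}|>1/4$ for some $r<s$, because $\liminf_{r\to0}g_{y,r}=0$. By Lemma \ref{lem:weak}, the set of such points also has $\Hc_{5s}$-content at most $Cs^{1-c}$. We conclude by letting $s\to0$.
\end{proof}

\begin{proposition}\label{prop:hyperplane}
Let $Z=\R^k\times Y$ be an $\RCD(0,N)$ space, with $k\ge0$ and $Y$ unbounded. Let $\tau$ be the first coordinate of any splitting $Z=\R\times Z'$. Then $\{\tau=0\}\cap\{\rk\le k\}$ has codimension at least $2$ in $Z$.
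\end{proposition}

\begin{proof}
Fix $(\xi,y)\in Z$. The functions $\sin(x_a-\xi_a)$, $1\le a\le k$, are bounded and are multiples of their own heat evolutions, so they can be used to compute the rank. By tensorization the same holds for any $f\in\cT(Y)$, regarded as a function on $Z$. The Gram matrix of these $k+1$ functions is diagonal, with entries $\cos^2(x_a-\xi_a)$ and $|\nabla f|^2$. Moreover
\[
\fint_{B_r(\xi,y)}|\nabla f|^2\di\meas_Z\ge C^{-1}\fint_{B_{r/2}(y)}|\nabla f|^2\di\meas_Y\,.
\]
Hence $\{\rk\le k\}\subset\R^k\times D$, where $D\subset Y$ is as in Lemma \ref{lem:zero}.

If $Y$ contains a line, then $Z$ splits off $\R^{k+1}$, and the sine functions alone show that $\{\rk\le k\}$ is empty. Otherwise every line in $Z$ has constant projection to $Y$. Since $\tau$ is a Busemann function of a line, it is then an affine function of the Euclidean variable. So $k\ge1$ and $\{\tau=0\}=H\times Y$ for a hyperplane $H\subset\R^k$.

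Let $H'\subset H$ be bounded and $r\le1$. The set $H'\times B_r(y)$ is covered by $Cr^{1-k}$ balls of radius $2r$, each of measure at most $Cr^k\meas_Y(B_r(y))$. The sum of their gauges $h_{c+1}$ is at most $Ch_c(B_r(y))$. By Lemma \ref{lem:zero}, $H\times D$ is $(c+1)$-negligible for every $0<c<1$.
\end{proof}

\section{The size of the singular set}

We begin with the constancy of the dimension.

\begin{theorem}\label{thm:constancy}
Let $E$ be almost minimizing in $\Omega$. Then $\partial E\cap\Omega\cap\{\rk<n\}$ and $(\partial E\cap\Omega)\setminus\cR_n$ have codimension at least $2$.
\end{theorem}

\begin{proof}
Since $X\setminus\cG$ has codimension at least $2$, the second claim follows from the first one and Corollary \ref{cor:dichotomy}. Fix $0<c<2$ and $0\le k<n$.

\smallskip\noindent\textbf{Step 1.} Assume that $E$ is minimizing. Let $S$ be the set of points of $\partial E\cap\Omega\cap\cG$ that have rank $k$ and at which every blow-up is split. By Corollary \ref{cor:three} it suffices to prove that $S$ is $c$-negligible.

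Let $x\in S$ and $r_i\to0$, and pass to a subsequence with a blow-up $F\subset Z$. By Corollary \ref{cor:dichotomy}, $Z=\R^k\times Y$ with $Y$ unbounded. As $F$ is split, $\partial F=\{\tau=0\}$ with $\tau$ as in Proposition \ref{prop:hyperplane}. The limit set $A$ of the sets $S\cap B_{r_i}(x)$ lies in $\partial F$ by (F5), so $A\cap\{\rk\le k\}$ is $c$-negligible. Proposition \ref{prop:stab}, applied to the rescaled spaces with $\delta=1/2$, shows that the ratio in \eqref{eq:density} tends to zero along this subsequence. The sequence $r_i$ was arbitrary, so Lemma \ref{lem:density} applies.

\smallskip\noindent\textbf{Step 2.} In the general case let $S=\partial E\cap\Omega\cap\cG\cap\{\rk=k\}$. Let $F\subset Z$ be a blow-up at $x\in S$. By (F5), $F$ is minimizing. By Corollary \ref{cor:dichotomy}, the essential dimension of $Z$ is at least $k+1$. So Step 1, applied to $F$ in $Z$, shows that $\partial F\cap\{\rk\le k\}$ is $c$-negligible. We conclude as before with Proposition \ref{prop:stab} and Lemma \ref{lem:density}.
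\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Statement i) follows from Theorem \ref{thm:constancy} and iii). The sharpness is discussed in Section \ref{sec:example}.

\smallskip\noindent\textbf{Proof of ii).} For minimizers this is Corollary \ref{cor:three}. In general, let $S_\delta$ be the set of points of $\partial E\cap\Omega$ that are not $(\delta,r)$-flat for any $r<\delta$. A point outside $\bigcup_mS_{1/m}$ is $(\delta_i,s_i)$-flat for some $\delta_i,s_i\to0$. It has a split blow-up, by Lemma \ref{lem:flat} with $r_i=\sqrt{\delta_i}\,s_i$.

It remains to estimate $S_\delta$. Flatness is defined by strict inequalities. By (F5), it therefore passes from a boundary point of a blow-up $F$ to the boundary points converging to it. Hence the limit set of $S_\delta$ consists of points of $\partial F$ that are not $(\delta,r)$-flat for any $r>0$. These form a set of codimension at least $3$, by Corollary \ref{cor:three} applied to $F$. By Remark \ref{rem:federer}, so does $S_\delta$.

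\smallskip\noindent\textbf{Proof of iii).} Let $x\in\partial E\cap\Omega\cap\cR_n$. Every blow-up at $x$ is an entire minimizer $F\subset\R^n$ with $0\in\partial F$. If $n\le7$ it is a half-space, so assume $n\ge8$. Set
\[
\Theta_E(x,r)=\frac{\omega_n}{\omega_{n-1}}\,\frac{r\Per_E(B_r(x))}{\meas(B_r(x))}\,,
\]
where $\omega_n$ is the volume of the unit ball of $\R^n$. The measure $\Per_F$ does not charge spheres. So by (F5) these ratios converge under blow-up to the Euclidean density ratios $\Theta_F$, also for converging centres and radii.

We use the following classical facts \cite{Maggi,Simon}. The function $\Theta_F(z,\cdot)$ is nondecreasing, and it tends to $1$ as the radius goes to zero for all $z\in\partial F$ outside a set of dimension at most $n-8$. By $\eps$-regularity there are $\eps,\lambda\in(0,1)$, depending only on $n$, such that $\Theta_F(0,1)\le1+2\eps$ implies $\Theta_F(0,\lambda)\le1+\eps$, and such that $F$ is a half-space if $\Theta_F(0,R)\le1+2\eps$ for all $R$.

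By compactness, $\Theta_E(x,r)\le1+2\eps$ implies $\Theta_E(x,\lambda r)\le1+2\eps$ when $r$ is small enough, depending on $x$. Thus, if $\liminf_{r\to0}\Theta_E(x,r)<1+2\eps$, this bound holds along a geometric sequence of radii. By monotonicity every blow-up then has $\Theta_F(0,\cdot)\le1+2\eps$, and $x\notin\Sing E$. So $\Sing E\cap\cR_n$ is covered by the sets
\[
T_j=\{x\in\partial E\cap\Omega\cap\cR_n:\ \Theta_E(x,r)\ge1+\eps\text{ for all }r<1/j\}\,.
\]
In a blow-up at a point of $T_j$, each point $z$ of the limit set of $T_j$ satisfies $\Theta_F(z,\cdot)\ge1+\eps$. The limit set therefore has dimension at most $n-8$, and we conclude by Remark \ref{rem:federer}.
\end{proof}

\section{An example}\label{sec:example}

Two of the exponents in Theorem \ref{thm:main} are sharp for familiar reasons. In the half-space $\R^{n-1}\times[0,\infty)$, with $n\ge2$, the set $\{x_1<0\}$ is minimizing and its singular set $\{x_1=x_n=0\}$ has codimension exactly $2$. The Simons cone shows that the exponent $8$ is sharp. For the remaining exponents we use a weighted version of the minimizing hyperplanes through the vertex of a cone over a small sphere, see \cite{DJX}. The weight allows the order of volume growth to approach $3$.

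\begin{proposition}
Let $a>1$ and $\kappa=2\sqrt a/(a+1)\in(0,1)$. In polar coordinates $(\rho,\vartheta)$ on $\R^2$, let
\[
X=\{|\vartheta|\le\kappa\pi/2\}\,,\qquad w=\rho\cos(\vartheta/\kappa)\,,\qquad\meas=w^a\mathscr L^2\,.
\]
With the Euclidean distance, $X$ is an $\RCD(0,2+a)$ space and $E=\{\vartheta<0\}$ is minimizing in $X$.
\end{proposition}

\begin{proof}
The wedge $X$ is convex, and $w$ is concave on it because $\kappa<1$. This gives the $\RCD(0,2+a)$ condition. Let $\psi=\rho^{a+1}\cos^{2a}(\vartheta/\kappa)/(a+1)$, which vanishes on the sides of the wedge. By the choice of $\kappa$ and Bernoulli's inequality,
\[
|\nabla\psi|^2=\rho^{2a}\cos^{4a}(\vartheta/\kappa)\big(1+a\tan^2(\vartheta/\kappa)\big)\le\rho^{2a}\cos^{4a}(\vartheta/\kappa)\big(1+\tan^2(\vartheta/\kappa)\big)^a=w^{2a}\,.
\]
The field $b=(-\partial_2\psi,\partial_1\psi)$, extended by zero, is divergence free on $\R^2$. It satisfies $|b|\le w^a$ on $X$, and $b=w^ae_2$ on $\partial E$. Let $E\triangle F$ be bounded and let $\chi$ be a smooth cut-off function equal to $1$ near the closure of $E\triangle F$. Then
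\[
\int\chi\di\Per_F\ge\int_Fb\cdot\nabla\chi\di\mathscr L^2=\int_Eb\cdot\nabla\chi\di\mathscr L^2=\int\chi\di\Per_E\,,
\]
so $E$ is minimizing.
\end{proof}

The only blow-up at the vertex is $E\subset X$ itself, and $X$ contains no line. The vertex has codimension exactly $2+a$. Letting $a\downarrow1$ shows that the exponent $3$ in Theorem \ref{thm:main} ii) and in \eqref{eq:mink} is sharp.

Finally, a point of $\partial E$ at distance less than $r\cot(\kappa\pi/2)$ from the vertex has no touching balls of radius $r$. These points have perimeter $c(a)r^{1+a}$, so the exponent $2$ in Theorem \ref{thm:balls} is sharp as well. Products with $\R^{n-2}$ give the same examples in every essential dimension $n\ge2$.

\end{document}
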